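\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Ho}{\mathbb{H}^1}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hess}{\nabla_H^2}
\newcommand{\detp}{\operatorname{det}_+}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
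\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[The sharp ABP estimate]{The sharp Alexandrov--Bakelman--Pucci estimate and the Dirichlet problem for non-divergence form equations in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Heisenberg group $\Hn$, of homogeneous dimension $Q=2n+2$, we determine the optimal exponent in the determinant form of the Alexandrov--Bakelman--Pucci estimate for operators $\sum a_{jk}X_jX_k$ with measurable coefficients. It equals $Q+1$. The estimate with the $L^Q$ norm is false even if the constant may depend on the ellipticity: there is a uniformly elliptic operator with a nonzero compactly supported solution whose second horizontal derivatives lie in $L^{Q+4/5}$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the maximum principle for the operators
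\begin{equation}\label{L}
L=\sum_{j,k=1}^{m}a_{jk}(g)X_jX_k,\qquad m=2n,
\end{equation}
in a bounded open subset $\Om$ of the Heisenberg group $\Hn=\R^m\times\R$. Points are denoted by $g=(z,y)$, and
\[
X_j=\pa_{z_j}-\tfrac12(Jz)_j\,\pa_y,
\]
where $J$ is block diagonal with $n$ blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The matrix $A=(a_{jk})$ is measurable, symmetric and positive definite. We write $Q=m+2$ for the homogeneous dimension, and $\hess u=\big(\frac12(X_jX_k+X_kX_j)u\big)$ for the horizontal Hessian. The space $S^{2,p}(\Om)$ consists of the functions with $u,X_ju,X_jX_ku\in L^p(\Om)$.

For an elliptic operator in a domain of $\R^N$, the Alexandrov--Bakelman--Pucci (ABP) estimate bounds $\sup_\Om u-\sup_{\pa\Om}u$ by the $L^N$ norm of $(Lu)^-/(\det A)^{1/N}$, with a constant independent of $A$, see \cite[Chapter 9]{GT}. Its counterpart for \eqref{L} is
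\begin{equation}\label{abp}
\sup_\Om u\le\sup_{\pa\Om}u+C\,\left\|\frac{(Lu)^-}{(\det A)^{1/m}}\right\|_{L^p(\Om)},
\end{equation}
and the problem is to find the exponents $p$ for which it holds. The classical proof applies the area formula to the gradient. It is not available here, because the horizontal gradient maps a space of dimension $m+1$ into one of dimension $m$.

Danielli, Garofalo and Nhieu \cite{DGN} showed that \eqref{abp} fails for $p<Q$. For each such $p$ they constructed a matrix with
\begin{equation}\label{ell}
\lambda I\le A(g)\le\lambda^{-1}I
\end{equation}
for some $\lambda>0$, whose Dirichlet problem has more than one solution in $S^{2,p}$. Their work left the question whether the estimate holds with $p=Q$, at least under \eqref{ell} and with $C$ depending on $\lambda$. Maximum principles of Alexandrov type for horizontally convex functions were later found in \cite{GuM}, \cite{GaT} and \cite{BCK}, but they involve quantities that are not bounded pointwise by $Lu$. For matrices close to the identity there is the Cordes theory of \cite{DM}. Very recently, estimates of Alexandrov and Krylov type were obtained for kinetic equations with rough coefficients, see \cite{HZ}, \cite{LMM} and \cite{LMMNSZ}. In those equations the second order part is built on commuting vector fields.

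We prove that the optimal exponent is $Q+1$. For a symmetric matrix $M$, let $\detp M=\det M$ if $M$ is positive definite, and $\detp M=0$ otherwise. Diameters refer to the Carnot--Carath\'eodory distance.

\begin{thm}\label{T:abp}
Let $n\ge1$. There is a constant $C_n$ such that, for every bounded open set $\Om\subset\Hn$ and every $u\in S^{2,Q+1}_{loc}(\Om)\cap C(\overline\Om)$,
\begin{equation}\label{geom}
\sup_\Om u\le\sup_{\pa\Om}u+C_n(\diam\Om)^{\frac{Q+2}{Q+1}}\left(\int_\Om\big(\detp(-\hess u)\big)^{\frac{Q+1}{m}}dg\right)^{\frac1{Q+1}}.
\end{equation}
Consequently, \eqref{abp} holds with $p=Q+1$ and $C=C_n(\diam\Om)^{\frac{Q+2}{Q+1}}$ for every measurable positive definite $A$.
\end{thm}

No smaller exponent is possible.

\begin{thm}\label{T:sharp}
Let $1\le p<Q+1$, $g_0\in\Om$ and $\eta>0$. There exist $u\in C_0^\infty(\Om)$ and a positive definite $A\in C^\infty(\overline\Om)$ such that
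\[
\det A\equiv1,\qquad u(g_0)=1,\qquad \|Lu\|_{L^p(\Om)}<\eta.
\]
\end{thm}

The ellipticity of these matrices is not controlled as $\eta\to0$. The next theorem shows that the $L^Q$ estimate cannot be saved by assuming \eqref{ell}. It answers the question above in the negative, in every Heisenberg group.

\begin{thm}\label{T:nonunique}
Let $n\ge 1$ and $p=Q+\frac45$. There is $\lambda=\lambda(n)>0$ with the following property. For every $u_0\in C_0^\infty(\Om)$ and $\eta>0$ there exist a measurable $A$ satisfying \eqref{ell}, and a continuous $u\in S^{2,p}(\Om)$ with compact support in $\Om$, such that
\[
Lu=0\ \text{ a.e. in }\Om,\qquad \sup_\Om|u-u_0|\le\eta.
\]
Moreover, no estimate \eqref{abp} with exponent at most $Q+\frac45$ and $C=C(\lambda,\Om)$ holds for all $u\in C_0^\infty(\Om)$ and all smooth $A$ satisfying \eqref{ell}.
\end{thm}

Thus the Dirichlet problem has at most one solution in $S^{2,Q+1}_{loc}(\Om)\cap C(\overline\Om)$, and uniqueness fails in $S^{2,Q+4/5}$. Theorems \ref{T:abp} and \ref{T:sharp} settle \eqref{abp} for every $p$ when $C$ is independent of $A$. When $C$ may depend on $\lambda$, we do not decide whether it holds for all $\lambda$ in the range $Q+\frac45<p<Q+1$.

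Our counterexamples involve a barrier resembling the one used by Garofalo and Munive \cite[Section 4]{GM} to estimate the Green function at characteristic points, which goes back to \cite{CGN} and \cite{LU}. It is a function of the fundamental solution $\Gamma$ of the sub-Laplacian, considered on the ring between two \emph{$X$-balls}, that is, two superlevel sets of $\Gamma$. Our barrier has a logarithmic profile on a very wide ring, and we use it as a perturbation. In $\Ho$ the eigenvalues of $\hess\log\Gamma$ are in the ratio $-1:3$. Since $Q=4$, all dyadic rings contribute equally to the square integral of this Hessian, and the errors caused by truncation are negligible. As a result, the second variation of $\int(\det\hess u)^{p/2}$ at $u=|z|^2/2$ in the direction of the barrier is negative when $p<5$. Both counterexamples come from repeating such perturbations on many small balls.

Theorem \ref{T:abp} is proved by comparison with a barrier, which now has to be adapted to the right-hand side. We obtain it from a Monge--Amp\`ere equation on a compact quotient of $\Hn$. Its size is controlled by a new monotonicity formula, Proposition \ref{P:mono}, for a regularized version of
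\[
\int\!\!\int_{\{r>0\,:\ \hess u+irJ>0\}}r^2\det(\hess u+irJ)\,dr\,dg.
\]
The weight $r^2$ turns the commutator terms into an exact derivative in $r$. It also makes this functional homogeneous of degree $m+3=Q+1$ in $u$.Several of our tools have predecessors. Monge--Amp\`ere barriers in proofs of ABP estimates go back to Krylov, see \cite{Kr} and also \cite{KT}. Such equations on compact affine manifolds were studied in \cite{CY}, and flows were used to prove inequalities for Hessian integrals in \cite{TW}. Integrals of the determinant of a Hermitian pencil occur in the CR Morse inequalities \cite{HM}. The use of quasiconvex envelopes and the iteration in Section \ref{S:proofs} follow Euclidean models, see \cite{Da}, \cite{Sv}, \cite{Yan} and \cite{AFS}.

The paper is organized as follows. Section \ref{S:prel} fixes notation and contains the facts on quasiconvex functions that we need. In Section \ref{S:flow} we prove long time existence for a class of parabolic equations. Section \ref{S:mono} establishes the monotonicity formula and constructs the barriers for Theorem \ref{T:abp}. In Section \ref{S:xballs} we use the barriers on $X$-balls to bound the homogeneity of quasiconvex functions from below. The three theorems are proved in Section \ref{S:proofs}.

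\section{Preliminaries}\label{S:prel}

The group law is $(z,y)(z',y')=(z+z',y+y'+\frac12\langle z,Jz'\rangle)$, and the dilations are $\delta_r(z,y)=(rz,r^2y)$. The Carnot--Carath\'eodory balls $B_d(g,r)$ have Lebesgue measure $|B|r^Q$, where $B=B_d(0,1)$, and their boundaries are null sets. Hence the Vitali covering theorem and the Lebesgue differentiation theorem hold for them. For $\vf\in C_0^\infty(B)$ we put
\[
\vf_{g,r}(g')=r^2\vf(\delta_{1/r}(g^{-1}g')).
\]
The distribution of $X_jX_k\vf_{g,r}$ on $B_d(g,r)$ is that of $X_jX_k\vf$ on $B$, when both measures are normalized. We denote by $\Sym_m$ the real symmetric $m\times m$ matrices, with the operator norm.

Let $X_{m+1}=T=\pa_y$. When $J$ is combined with matrices of order $m+1$, we border it with a zero row and a zero column. Then $[X_j,X_k]=J_{jk}T$ for $1\le j,k\le m+1$. We set
\begin{equation}\label{fullhess}
\nabla\vf=(X_1\vf,\dots,X_{m+1}\vf),\qquad (\nabla^2\vf)_{jk}=X_jX_k\vf-\tfrac12J_{jk}T\vf .
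\end{equation}
The symmetric matrix $\nabla^2\vf$ is the Euclidean Hessian of $\vf$ in the frame $X_1,\dots,X_{m+1}$. Its upper left $m\times m$ block is $\hess\vf$. The right-invariant fields $Y_j=X_j+(Jz)_jT$, $j\le m$, commute with all the $X_k$.

Let $\cN$ be the compact quotient of $\Hn$ by left translations in the lattice $\mathbb Z^m\times\frac12\mathbb Z$. We identify functions on $\cN$ with invariant functions on $\Hn$. Integrals over $\cN$ are taken with respect to Lebesgue measure, normalized to have mass one. The $X_j$ descend to divergence free vector fields on $\cN$.

\subsection{Quasiconvex functions}

\begin{definition}
A locally bounded Borel function $F:\Sym_m\to\R$ is \emph{$X$-quasiconvex} if
\[
\int_{\Hn}\big[F(M+\hess\vf)-F(M)\big]dg\ge0\qquad\text{for all }M\in\Sym_m,\ \vf\in C_0^\infty(\Hn).
\]
It is \emph{rank-one convex} if $s\mapsto F(M+s\,\nu\otimes\nu)$ is convex for all $M$ and $\nu\in\R^m$.
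\end{definition}

\begin{lemma}\label{L:rankone}
An $X$-quasiconvex function is rank-one convex. A locally uniformly bounded family of rank-one convex functions is locally uniformly Lipschitz.
\end{lemma}

\begin{proof}
Let $\nu\ne0$, $s_1<0<s_2$ and $\theta s_1+(1-\theta)s_2=0$. Choose a smooth $1$-periodic $w$ with $s_1\le w''\le s_2$, such that $w''$ equals $s_1$ and $s_2$ on subsets of $[0,1]$ of measure close to $\theta$ and $1-\theta$. Let $\chi\in C_0^\infty(B)$, $0\le\chi\le1$, be equal to $1$ on an open set $B'$. The functions $\vf_l=l^{-2}\chi\,w(l\langle\nu,z\rangle)$ satisfy
\[
\hess\vf_l=\chi\,w''(l\langle\nu,z\rangle)\,\nu\otimes\nu+O(1/l),
\]
with no error on $B'$. Test with $\vf_l$, let $l\to\infty$, and then let $|B\setminus B'|\to0$. This gives $F(M)\le\int_0^1F(M+w''(s)\nu\otimes\nu)ds$, and convexity follows. For the second assertion, note that $\Sym_m$ has a basis of matrices $\nu\otimes\nu$. In the corresponding coordinates our functions are convex in each variable separately.
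\end{proof}

For a continuous $f:\Sym_m\to[0,\infty)$ we define
\[
\hat f(M)=\inf_{\vf\in C_0^\infty(B)}\frac1{|B|}\int_Bf(M+\hess\vf)\,dg.
\]
This function is upper semicontinuous and $0\le\hat f\le f$. If $f$ is even and homogeneous of degree $p$, then so is $\hat f$.

\begin{lemma}\label{L:envelope}
If $U\subset\Hn$ is bounded and open, and $H\in C(\overline U,\Sym_m)$, then
\begin{equation}\label{relax}
\inf_{\psi\in C_0^\infty(U)}\int_Uf(H+\hess\psi)\,dg\le\int_U\hat f(H)\,dg.
\end{equation}
Moreover, $\hat f$ is the largest $X$-quasiconvex function not exceeding $f$.
\end{lemma}

\begin{proof}
Let $\eta>0$, and let $g\in U$ be a Lebesgue point of $\hat f(H)$. If $\vf$ is almost optimal for the matrix $H(g)$, then for all small $r$
\[
\int_{B_d(g,r)}f(H+\hess\vf_{g,r})\le\int_{B_d(g,r)}\big(\hat f(H)+\eta\big).
\]
By Vitali's theorem, finitely many disjoint balls of this kind cover $U$ up to a set of measure $\eta$. We take for $\psi$ the sum of the corresponding functions, and \eqref{relax} follows.

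Applying \eqref{relax} with $U=B$ and $H=M+\hess\vf$, $\vf\in C_0^\infty(B)$, we get $|B|\hat f(M)\le\int_B\hat f(M+\hess\vf)$. By dilation, $\hat f$ is $X$-quasiconvex. Any $X$-quasiconvex $F\le f$ satisfies $F\le\hat f$, by the definition of $\hat f$.
\end{proof}

\section{Parabolic equations of Monge--Amp\`ere type}\label{S:flow}

In this section and the next we fix $\ve>0$, and for $\vf\in C^\infty(\cN)$ we set
\[
W[\vf]=W_0+\nabla^2\vf,\qquad W_0=\diag(1,\dots,1,1/\ve).
\]

\begin{definition}
A pair $(\cU,\cG)$ is \emph{admissible} if:
\begin{enumerate}
\item[1)] $\cU\subset\Sym_{m+1}$ is an open convex set of positive definite matrices, and $W_0\in\cU$;
\item[2)] $\cG:\cU\to\R$ is smooth and concave, and its gradient $D\cG$ is positive definite;
\item[3)] $\cG(W)\to-\infty$ as $W$ tends to a point of $\pa\cU$.
\end{enumerate}
\end{definition}

Given such a pair, $c\in\{0,1\}$, and $\psi,\vf_0\in C^\infty(\cN)$ with $W[\vf_0]\in\cU$ everywhere, we consider
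\begin{equation}\label{flow}
\pa_t\vf=\cG(W[\vf])-c(\vf+\psi),\qquad\vf(\cdot,0)=\vf_0.
\end{equation}
This equation is strictly parabolic in the usual sense, and concave in the second derivatives. We use the following classical facts, which combine short time existence with the Evans--Krylov and Schauder estimates, see \cite{Kr} and \cite[Chapter XIV]{Li}. The problem has a smooth solution on a maximal interval $[0,t_*)$. If $t_*$ were finite, the solution could not have both $\vf$ bounded and $W[\vf]$ in a compact subset of $\cU$.

\begin{proposition}\label{P:exist}
The solution of \eqref{flow} exists for all $t\ge0$, and
\begin{equation}\label{dot}
|\pa_t\vf|\le e^{-ct}\max_\cN|\pa_t\vf(\cdot,0)|.
\end{equation}
If $c=0$, then also $\vf\ge\min\vf_0+t\,\cG(W_0)$ and $|T\vf|\le\max|T\vf_0|$.
\end{proposition}

\begin{proof}
Let $\cL v=\tr(D\cG(W[\vf])\nabla^2v)$ and $\mathcal P=\pa_t-\cL+c$. Then $\mathcal P\pa_t\vf=0$, which gives \eqref{dot}. If $c=0$, then $\mathcal PT\vf=0$, and at a spatial minimum of $\vf$ we have $W[\vf]\ge W_0$. This gives the last two bounds.

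Suppose that $t_*<\infty$. By \eqref{dot}, the functions $\vf$, $\pa_t\vf$ and $\cG(W[\vf])$ are bounded. If $Y$ is one of $Y_1,\dots,Y_m,T$, we differentiate \eqref{flow} twice along $Y$ and use concavity to find
\[
\mathcal PY^2\vf\le-cY^2\psi\qquad\text{on }\Hn\times[0,t_*).
\]
Since $T^2\vf$ is a function on $\cN$, it follows that $T^2\vf\le C_0$ for some $C_0>0$.

Next, choose $\kappa>0$ with $W_0-\kappa I\in\cU$. By concavity,
\[
\cL\vf\le\cG(W[\vf])-\cG(W_0-\kappa I)-\kappa\tr D\cG\le C-\kappa\tr D\cG.
\]
Also, $\cL|z|^2\le2\tr D\cG$. For $j\le m$ we have
\begin{equation}\label{YY}
Y_j^2\vf=X_j^2\vf+2(Jz)_jX_jT\vf+(Jz)_j^2T^2\vf,
\end{equation}
and the same formula holds for $\psi$. Take $b>C_0$ so large that $|Y_j^2\psi|\le b(1+|z|^2)$ and $|Y_j^2\vf_0|\le b(1+|z|^2)$. Set
\[
v=Y_j^2\vf-b(1+|z|^2)-2b\kappa^{-1}\vf.
\]
The preceding inequalities give $\mathcal Pv\le C$ and $v(\cdot,0)\le C$. The function $v$ is periodic in $y$. By \eqref{YY} it tends to $-\infty$ as $|z|\to\infty$, uniformly on compact subintervals of $[0,t_*)$. The maximum principle therefore applies, and $v$ is bounded above on $\Hn\times[0,t_*)$.

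By \eqref{YY} again, $Y_j^2\vf$ is the value of the quadratic form $\nabla^2\vf$ on the vector $Y_j$. Hence, on a compact fundamental domain of $\cN$, the positive form $W[\vf]$ is bounded on each vector of the frame $Y_1,\dots,Y_m,T$. So $W[\vf]$ is bounded. Since $\cG(W[\vf])$ is bounded too, $W[\vf]$ stays in a compact subset of $\cU$. This contradicts $t_*<\infty$.
\end{proof}

We need two admissible pairs. For a positive definite $W\in\Sym_{m+1}$, let $W'\in\Sym_m$ be the Schur complement of its last diagonal entry,
\begin{equation}\label{schur}
\langle W'\xi,\xi\rangle=\min_{s\in\R}\,\langle W(\xi,s),(\xi,s)\rangle,
\end{equation}
and put
\[
\gamma=\ve W_{m+1,m+1},\qquad \Theta(W)=\gamma\,(\det W')^{\frac{m+3}m},\qquad P(r)=\det(W+irJ).
\]
The Hermitian matrix $i(W')^{-1/2}J(W')^{-1/2}$ has eigenvalues $\pm1/\mu_j$, with $0<\mu_1\le\dots\le\mu_n$. Since $J$ has determinant one on $\R^m$, we have $\prod\mu_j^2=\det W'$ and
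\begin{equation}\label{P}
\ve P(r)=\gamma\prod_{j=1}^n(\mu_j^2-r^2).
\end{equation}
Moreover, $W+irJ$ is positive definite exactly when $|r|<\mu_1$. For $0<\eta<1$ let
\[
\cU_\eta=\{W>0:\ \ve\det W>\eta\}.
\]
For $W\in\cU_\eta$ we define $h=h(W)\in(0,\mu_1)$ by $\ve P(h)=\eta$.

\begin{lemma}\label{L:pairs}
The pairs $(\{W>0\},\log\Theta)$ and $(\cU_\eta,-1/h)$ are admissible.
\end{lemma}

\begin{proof}
We have $\log\Theta=\log(\ve\det W)+\frac3m\log\det W'$, and by \eqref{schur} the map $W\mapsto W'$ is concave and nondecreasing. This proves the first claim.

By \eqref{P}, $P'<0$ on $(0,\mu_1)$. So $h$ is well defined and smooth, and it tends to $0$ at $\pa\cU_\eta$. Its gradient is a positive multiple of the real part of $(W+ihJ)^{-1}$, which is positive definite. Since $\log\det$ is concave on positive Hermitian matrices, the set $\{(W,r):W+irJ>0,\ \ve\det(W+irJ)\ge\eta\}$ is convex. Therefore $h$ is concave, and so is $-1/h$.
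\end{proof}

\section{A monotonicity formula and the construction of barriers}\label{S:mono}

Let $\vf\in C^\infty(\cN)$, with $W=W[\vf]>0$, and write $\tau=T\vf$. For $|r|<\mu_1$ we set
\[
G=(W+irJ)^{-1},\qquad P(r)\,G=S(r)+iR(r),
\]
with $S$ real symmetric and $R$ real antisymmetric. The matrix $S+iR$ is positive definite. For a matrix field $Z$ we write $(\Div Z)_j=\sum_kX_kZ_{jk}$.

\begin{lemma}\label{L:div}
With the divergence taken at fixed $r$,
\begin{equation}\label{div}
r^2\Div S=-\tfrac12\,\pa_r(r^2R)\,\nabla\tau,\qquad\Div R=\tfrac12\,(\pa_rS)\,\nabla\tau.
\end{equation}
Furthermore,
\begin{equation}\label{zero}
\int_\cN\langle S(0)\nabla\tau,\nabla\tau\rangle=\int_\cN P(0)\,T\tau.
\end{equation}
\end{lemma}

\begin{proof}
We sum over repeated indices from $1$ to $m+1$. By \eqref{fullhess},
\[
X_kW_{\alpha\beta}-X_\alpha W_{k\beta}=J_{k\alpha}X_\beta\tau-\tfrac12J_{\alpha\beta}X_k\tau+\tfrac12J_{k\beta}X_\alpha\tau.
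\]
Differentiating $PG$, and exchanging the names of $k$ and $\alpha$ in the second term, we find
\[
X_k(PG_{jk})=P\big(G_{jk}G_{\beta\alpha}-G_{j\alpha}G_{\beta k}\big)X_kW_{\alpha\beta}
=PG_{jk}G_{\beta\alpha}\big(X_kW_{\alpha\beta}-X_\alpha W_{k\beta}\big).
\]
Hence
\begin{equation}\label{divPG}
\Div(PG)=P\big(GJG^{\mathsf T}-\tfrac12\tr(GJ)G+\tfrac12GJG\big)\nabla\tau.
\end{equation}
Now $G^{\mathsf T}=\overline G$ and $\overline G-G=2ir\,GJ\overline G$, so that $PGJG^{\mathsf T}=-R/r$. Also, $\pa_r(PG)=iP\big(\tr(GJ)G-GJG\big)$. Thus
\[
\Div(S+iR)=\Big(-\frac Rr+\frac i2\,\pa_r(S+iR)\Big)\nabla\tau,
\]
and \eqref{div} follows by taking real and imaginary parts.

At $r=0$ the matrix $G$ is real and symmetric, and \eqref{divPG} reads $\Div S(0)=\frac32P\,GJG\nabla\tau$. This vector is orthogonal to $\nabla\tau$. Therefore
\[
TP(0)=\tr(S(0)\nabla^2\tau)=X_j\big(S(0)\nabla\tau\big)_j.
\]
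We multiply by $\tau$ and integrate by parts to obtain \eqref{zero}.
\end{proof}

For $W\in\cU_\eta$ we define
\[
\Psi(W)=\ve\int_0^{h}r^2\big(P(r)-P(h)\big)dr,\qquad h=h(W).
\]

\begin{proposition}\label{P:mono}
Let $\vf$ be a smooth solution of $\pa_t\vf=-1/h(W[\vf])$ on $\cN$, and let $\xi=\nabla h+\frac i2\nabla\tau$. Then
\[
\frac d{dt}\int_\cN\Psi(W[\vf])=-\ve\int_\cN\xi^*\big(S(h)+iR(h)\big)\xi\le0.
\]
\end{proposition}

\begin{proof}
The quantity $P(h)=\eta/\ve$ is constant, and the integrand in $\Psi$ vanishes at $r=h$. Hence
\[
\pa_t\Psi=\ve\tr(\mathcal S\,\nabla^2\pa_t\vf),\qquad \mathcal S=\int_0^hr^2S(r)\,dr.
\]
By the first identity in \eqref{div}, $\Div\mathcal S=h^2S(h)\nabla h-\frac12h^2R(h)\nabla\tau$. Since $\nabla\pa_t\vf=h^{-2}\nabla h$, an integration by parts gives
\begin{equation}\label{first}
\frac d{dt}\int_\cN\Psi=-\ve\int_\cN\Big(\langle S(h)\nabla h,\nabla h\rangle-\tfrac12\langle R(h)\nabla\tau,\nabla h\rangle\Big).
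\end{equation}

To complete the square, let $\mathcal R=\int_0^hR(r)\,dr$. By the second identity in \eqref{div},
\[
\Div\mathcal R=R(h)\nabla h+\tfrac12\big(S(h)-S(0)\big)\nabla\tau.
\]
On the other hand, $\mathcal R$ is antisymmetric and $P'(r)=-\tr(R(r)J)$. Therefore
\[
\int_\cN\langle\Div\mathcal R,\nabla\tau\rangle=-\int_\cN\mathcal R_{jk}X_kX_j\tau
=-\frac12\int_\cN\tr(\mathcal RJ)\,T\tau=\frac12\int_\cN\big(P(h)-P(0)\big)T\tau.
\]
The terms evaluated at $r=0$ cancel by \eqref{zero}, and $\int_\cN P(h)T\tau=0$ because $P(h)$ is constant. We are left with
\begin{equation}\label{second}
0=\int_\cN\Big(\tfrac14\langle S(h)\nabla\tau,\nabla\tau\rangle-\tfrac12\langle R(h)\nabla\tau,\nabla h\rangle\Big).
\end{equation}
The sum of the integrands on the right of \eqref{first} and \eqref{second} is $\xi^*(S(h)+iR(h))\xi$. This proves the formula.
\end{proof}

The main result of this section is the following inequality, whose constant does not depend on $\ve$.

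\begin{thm}\label{T:integral}
If $\vf_0\in C^\infty(\cN)$ and $W[\vf_0]>0$ everywhere, then
\[
\int_\cN\Theta(W[\vf_0])\ge1.
\]
\end{thm}

\begin{proof}
Let $c_n=\int_0^1r^2(1-r^2)^ndr$. We first claim that on $\cU_\eta$
\begin{equation}\label{sandwich}
c_n\,\gamma\,h^{m+3}\le\Psi\le c_n\,\Theta.
\end{equation}
Indeed, let $0\le r\le h$. Writing $\mu_j^2-r^2=(\mu_j^2-h^2)+(h^2-r^2)$ in \eqref{P}, we see that $\ve(P(r)-P(h))\ge\gamma(h^2-r^2)^n$. This gives the lower bound. Next, let $\bar\mu=(\det W')^{1/m}\ge h$ be the geometric mean of the $\mu_j$. Two applications of the arithmetic-geometric mean inequality give
\[
\prod_j\Big(1-\frac{r^2}{\mu_j^2}\Big)\le\Big(1-\frac{r^2}n\sum_j\mu_j^{-2}\Big)^n\le\Big(1-\frac{r^2}{\bar\mu^2}\Big)^n.
\]
Thus $\ve P(r)\le\gamma(\bar\mu^2-r^2)^n$, which gives the upper bound.

Take $\eta$ so small that $W[\vf_0]\in\cU_\eta$ everywhere. By Proposition \ref{P:exist} and Lemma \ref{L:pairs}, the flow $\pa_t\vf=-1/h$ starting from $\vf_0$ exists for all time. Along it $\tau$ is bounded, and $\vf\ge\min\vf_0-t/h_0$, where $h_0=h(W_0)=(1-\eta^{1/n})^{1/2}$. The function $\gamma=1+\ve T\tau$ is a probability density on $\cN$, and
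\[
\int_\cN\frac\gamma h=-\int_\cN(1+\ve T\tau)\,\pa_t\vf=-\frac d{dt}\int_\cN\Big(\vf-\frac\ve2\tau^2\Big).
\]
The integral of this quantity over $[0,t]$ is at most $t/h_0+C$, with $C$ independent of $t$. Hence $\inf_t\int_\cN\gamma/h\le1/h_0$. By Jensen's inequality, \eqref{sandwich} and Proposition \ref{P:mono}, at every time
\[
\Big(\int_\cN\frac\gamma h\Big)^{-(m+3)}\le\int_\cN\gamma h^{m+3}\le\frac1{c_n}\int_\cN\Psi(W[\vf])
\le\frac1{c_n}\int_\cN\Psi(W[\vf_0])\le\int_\cN\Theta(W[\vf_0]).
\]
So the last integral is at least $h_0^{m+3}$. We conclude by letting $\eta\to0$.
\end{proof}

\begin{corollary}\label{C:barrier}
There is a constant $K=K(n)$ with the following property. For every $\ve>0$ and every positive $f\in C^\infty(\cN)$ with $\int_\cN f=1$, there exists $\vf\in C^\infty(\cN)$ such that
\[
W[\vf]>0,\qquad\osc\vf\le K,\qquad\Theta(W[\vf])\ge e^{-2-K}f.
\]
\end{corollary}

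\begin{proof}
We solve \eqref{flow} with $\cG=\log\Theta$, $c=1$, $\psi=\log f$ and $\vf_0=0$, and we stop at a time when $|\pa_t\vf|\le1$. Then
\begin{equation}\label{twosided}
fe^{\vf-1}\le\Theta(W[\vf])\le fe^{\vf+1}.
\end{equation}
Theorem \ref{T:integral} and the upper bound give $\max\vf\ge-1$.

Let $v=\max\vf-\vf\ge0$. Since $I+\hess\vf>0$, along every horizontal line of unit speed we have $v''\le1$. A nonnegative function on $\R$ with this property satisfies $(v')^2\le2v$. Hence the horizontal gradient of $\vf$ is bounded by $(2\osc\vf)^{1/2}$. It follows that $\osc\vf\le K=2(\diam\cN)^2$. So $\vf\ge-1-K$, and the lower bound in \eqref{twosided} finishes the proof.
\end{proof}

\section{Barriers on $X$-balls and the homogeneity of quasiconvex functions}\label{S:xballs}

We begin in $\Ho$. By \cite{Fo}, the fundamental solution of the sub-Laplacian is $\Gamma=c\rho^{-2}$, where $\rho=(|z|^4+16y^2)^{1/4}$. The $X$-balls centered at the origin are therefore the sets $\{\rho<r\}$. For $V\in GL(2,\R)$ the map $\ell_V(z,y)=(Vz,(\det V)y)$ is an automorphism of $\Ho$, and
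\begin{equation}\label{auto}
\hess(\vf\circ\ell_V)=V^{\mathsf T}\big((\hess\vf)\circ\ell_V\big)V.
\end{equation}
We write $\nu_\theta=(\cos\theta,\sin\theta)$ and $H_\theta=3I-4\nu_\theta\otimes\nu_\theta$.

\begin{lemma}\label{L:log}
Let $q$ be a quadratic form on $\Sym_2$ such that
\begin{equation}\label{qpos}
\int_{\Ho}q(\hess\vf)\,dg\ge0\qquad\text{for all }\vf\in C_0^\infty(\Ho).
\end{equation}
Then $\int_0^{2\pi}q(V^{\mathsf T}H_\theta V)\,d\theta\ge0$ for every $V\in GL(2,\R)$.
\end{lemma}

\begin{proof}
By \eqref{auto} we may assume that $V=I$. Let $\zeta=z_1+iz_2$ and $w=|z|^2+4iy$, so that $\log\rho=\frac12\operatorname{Re}\log w$. We have $(X_1w,X_2w)=2\bar\zeta\,(1,i)$ and $\hess w=2I$. Write $(\bar\zeta/w)(1,i)=v+iv'$ with $v,v'\in\R^2$. These two vectors are orthogonal, and
\[
|v|^2=|v'|^2=|z|^2\rho^{-4}=\operatorname{Re}(1/w).
\]
The horizontal gradient of $\log\rho$ is $v$, and
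\[
\hess\log\rho=|v|^2I-2(v\otimes v-v'\otimes v')=3|v|^2I-4\,v\otimes v.
\]

Fix $0\not\equiv\chi\in C_0^\infty((0,1))$, and for $l>1$ consider the barrier
\[
\vf_l=-\int_{\log\rho}^\infty\chi(s/l)\,ds.
\]
It is constant on the $X$-ball $\{\rho<1\}$ and vanishes outside the $X$-ball $\{\rho<e^l\}$. For $z\ne0$, with $s=\log\rho$ and $v=|v|\nu_\theta$,
\[
\hess\vf_l=|v|^2\big(\chi(s/l)H_\theta+l^{-1}\chi'(s/l)\,\nu_\theta\otimes\nu_\theta\big).
\]
The measure $|v|^4dg$ is invariant under dilations and under rotations of $z$. These maps act on $(s,\theta)$ by translations. Hence the image of $|v|^4dg$ under $(s,\theta)$ is $c'\,ds\,d\theta$, with $0<c'<\infty$. Consequently,
\[
\lim_{l\to\infty}\frac1l\int_{\Ho}q(\hess\vf_l)\,dg=c'\int_0^1\chi^2\,ds\int_0^{2\pi}q(H_\theta)\,d\theta.\qedhere
\]
\end{proof}

We apply this to the forms
\[
q_{a,b}(H)=a(a-1)H_{11}^2+b(b-1)H_{22}^2+2abH_{11}H_{22}-2bH_{12}^2.
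\]

\begin{lemma}\label{L:ab}
Let $a\ge b\ge1$, and suppose that $q_{a,b}$ satisfies \eqref{qpos}. Then $a+b>\frac{24}5$. If $a=b$, then $a+b\ge5$.
\end{lemma}

\begin{proof}
For $H=H_\theta$, the averages over $\theta$ of $H_{11}^2$, $H_{22}^2$, $H_{11}H_{22}$ and $H_{12}^2$ are $3$, $3$, $-1$ and $2$. Lemma \ref{L:log} with $V=\diag(\sigma^{1/4},\sigma^{-1/4})$ gives
\[
3a(a-1)\sigma+3b(b-1)\sigma^{-1}\ge2b(a+2)\qquad\text{for all }\sigma>0.
\]
Taking the infimum in $\sigma$ and squaring, we obtain
\begin{equation}\label{ab}
9a(a-1)(1-1/b)\ge(a+2)^2.
\end{equation}
If $a=b$, this says $3(a-1)\ge a+2$, that is, $a\ge\frac52$. If $a+b\le\frac{24}5$, then \eqref{ab} remains true when $b$ is increased to $\frac{24}5-a$. This is impossible, because
\[
\big(\tfrac{24}5-a\big)(a+2)^2-9a(a-1)\big(\tfrac{19}5-a\big)
=\big(a-\tfrac{14}5\big)^2\big(8a+\tfrac{12}5\big)+\tfrac3{25}a+\tfrac{48}{125}>0.\qedhere
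\]
\end{proof}

We return to $m=2n$. For $H\in\Sym_2$, let $H\oplus0\in\Sym_m$ be the matrix with upper left block $H$ and zeros elsewhere. We say that a function $F$ on $\Sym_m$ is \emph{$SL_2$-invariant} if $F(\tilde V^{\mathsf T}M\tilde V)=F(M)$ whenever $\tilde V=V\oplus I$ and $V\in SL(2,\R)$.

\begin{proposition}\label{P:exponent}
Let $p\ge1$, and let $F:\Sym_m\to[0,\infty)$ be continuous, rank-one convex and positively homogeneous of degree $p$. Suppose that $F$ vanishes on singular positive semidefinite matrices, that it is positive at some positive definite matrix, and that
\begin{equation}\label{block}
\int_{\Ho}\big[F(M+(\hess\vf\oplus0))-F(M)\big]dg\ge0\qquad\text{for all }M\in\Sym_m,\ \vf\in C_0^\infty(\Ho).
\end{equation}
Then $p>Q+\frac45$. If $F$ is also $SL_2$-invariant, then $p\ge Q+1$.
\end{proposition}

\begin{proof}
For $M>0$ and $\nu\ne0$, the convex function $s\mapsto F(M+s\nu\otimes\nu)$ vanishes at $s=-1/\langle M^{-1}\nu,\nu\rangle$. Hence
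\begin{equation}\label{growth}
F(M+s\,\nu\otimes\nu)\ge\big(1+s\langle M^{-1}\nu,\nu\rangle\big)F(M),\qquad s\ge0.
\end{equation}
In particular $F$ is monotone on positive definite matrices, and $F(I)>0$.

We touch $F$ from above. Let $\mathcal M$ be the set of positive definite matrices which are block diagonal, with a first block of order $2$ and $m-2$ blocks of order $1$. For $\delta>0$ consider on $\mathcal M$ the smooth function
\[
\Phi(M)=\exp\Big(\frac pm\tr\log M+\delta\tr\big((\log M)^2\big)\Big).
\]
We have $F/\Phi\le C\exp(2p\|\log M\|-\delta\|\log M\|^2)$. So $F/\Phi$ has a positive maximum on $\mathcal M$, at some matrix $M$. Let $\lambda_1\ge\lambda_2$ be the eigenvalues of its first block, let $\lambda_3,\dots,\lambda_m$ be its other diagonal entries, and set
\[
a_j=\frac pm+2\delta\log\lambda_j=\frac{\pa\log\Phi}{\pa\log\lambda_j}.
\]
Moving along the ray through $M$ and using the homogeneity of $F$, we find $\sum a_j=p$. Using \eqref{growth} with $\nu$ an eigenvector of one of the blocks, we find $a_j\ge1$. Thus $a=a_1$ and $b=a_2$ satisfy
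\begin{equation}\label{range}
a\ge b\ge1,\qquad a+b\le p-(m-2)=p-Q+4.
\end{equation}
If $F$ is $SL_2$-invariant, then $a=b$. Indeed, $F$ then depends on the first block only through its determinant, and for a given determinant $\Phi$ is least exactly when $\lambda_1=\lambda_2$.

Write the first block as $V^{\mathsf T}V$, where $V=\diag(\lambda_1,\lambda_2)^{1/2}O$ and $O$ is orthogonal. For $H\in\Sym_2$ let $M_s=M+s(V^{\mathsf T}HV\oplus0)$. We claim that
\begin{equation}\label{secondvar}
\frac1{\Phi(M)}\frac{d^2}{ds^2}\Big|_{s=0}\Phi(M_s)\le q_{a,b}(H)+2\delta\tr(H^2).
\end{equation}
By continuity it suffices to check this when $\varkappa=\lambda_1/\lambda_2>1$. Up to $O(s^3)$, the two eigenvalues of the first block of $M_s$ are
\[
\lambda_1\Big(1+sH_{11}+\frac{s^2H_{12}^2}{\varkappa-1}\Big),\qquad
\lambda_2\Big(1+sH_{22}-\frac{\varkappa s^2H_{12}^2}{\varkappa-1}\Big).
\]
If $d_1,d_2$ are the logarithms of the factors in parentheses, then $\log\Phi$ changes by $ad_1+bd_2+\delta(d_1^2+d_2^2)+O(s^3)$. Since $a-b=2\delta\log\varkappa$, the left-hand side of \eqref{secondvar} equals
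\[
q_{a,b}(H)+2\delta(H_{11}^2+H_{22}^2)+4\delta\,\frac{\log\varkappa}{\varkappa-1}\,H_{12}^2.
\]
The claim follows from $\log\varkappa\le\varkappa-1$.

Now take $H=\hess\vf(g)$ with $\vf\in C_0^\infty(\Ho)$. By \eqref{auto}, \eqref{block} and the choice of $M$, we have $\int_{\Ho}[\Phi(M_s)-\Phi(M)]dg\ge0$ for small $|s|$. Hence, by \eqref{secondvar},
\[
\int_{\Ho}\big[q_{a,b}(\hess\vf)+2\delta\tr\big((\hess\vf)^2\big)\big]dg\ge0.
\]
Let $\delta\to0$ along a sequence for which $(a,b)$ converges. The limit pair satisfies \eqref{range}, its form $q_{a,b}$ satisfies \eqref{qpos}, and $a=b$ in the invariant case. Lemma \ref{L:ab} gives both conclusions.
\end{proof}

\section{The maximum principle and non-uniqueness in the Dirichlet problem}\label{S:proofs}

We now prove Theorems \ref{T:abp}, \ref{T:sharp} and \ref{T:nonunique}.

\begin{proof}[Proof of Theorem \ref{T:abp}]
Let $p=Q+1=m+3$. Fix $r_0\le1$ such that $B_d(0,2r_0)$ projects injectively into $\cN$. The inequality \eqref{geom} is invariant under left translations and dilations. So we may assume that $0\in\Om$ and $\diam\Om=r_0$.

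Suppose first that $u\in C^\infty(\Om)$, and let $\Om'\Subset\Om$ be open. Define $f_0=(\detp(-\hess u))^{p/m}$ on $\overline{\Om'}$, and $f_0=0$ on the rest of $\cN$. This function is upper semicontinuous. Hence, if $\kappa>0$ and $\kappa^p>\int_\cN f_0$, there is a positive $f\in C^\infty(\cN)$ with $\int_\cN f=1$ and $f_0\le\kappa^pf$. With $K$ as in Corollary \ref{C:barrier}, let $b=(3e^{2+K})^{1/p}\kappa$. Choose $\ve>0$ so that $\ve|T^2u|\le b$ on $\overline{\Om'}$. Let $\vf$ be given by Corollary \ref{C:barrier}, and consider the barrier
\[
w=\tfrac12|z|^2+\vf.
\]

We claim that $u+bw$ has no local maximum in $\Om'$. At such a point we would have $b\nabla^2w\le-\nabla^2u$. For $W=W[\vf]$, this and \eqref{schur} give
\[
0<W'\le\hess w\le-b^{-1}\hess u,\qquad\gamma=1+\ve T^2w\le2.
\]
Consequently,
\[
e^{-2-K}f\le\Theta(W)\le2b^{-p}f_0\le\tfrac23e^{-2-K}f,
\]
which is absurd. Since $\osc_\Om w\le K+1$, we conclude that $\sup_{\Om'}u\le\sup_{\pa\Om'}u+(K+1)b$. Letting $\kappa^p$ decrease to $\int_\cN f_0$, we obtain
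\begin{equation}\label{interior}
\sup_{\Om'}u\le\sup_{\pa\Om'}u+C_n\Big(\int_{\overline{\Om'}}\big(\detp(-\hess u)\big)^{p/m}dg\Big)^{1/p}.
\end{equation}

For general $u$, group convolution provides smooth functions near $\overline{\Om'}$ which converge to $u$ uniformly, and whose horizontal Hessians converge in $L^p$. The function $M\mapsto(\detp M)^{p/m}$ is continuous and bounded by $\|M\|^p$. So \eqref{interior} passes to the limit. Exhausting $\Om$, we get \eqref{geom}. Finally, where $\hess u$ is negative definite, the arithmetic-geometric mean inequality gives
\[
m\,(\det A)^{1/m}\big(\det(-\hess u)\big)^{1/m}\le-Lu,
\]
and \eqref{abp} follows.
\end{proof}

For the counterexamples we introduce, for $0<\kappa<1$, the closed cone
\[
\cK_\kappa=\{M\in\Sym_m:\ \lambda_{\min}(M)\le-\kappa\|M\|,\ \ \lambda_{\max}(M)\ge\kappa\|M\|\}.
\]

\begin{proposition}\label{P:vanish}
\begin{enumerate}
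\item[i)] If $1\le p<Q+1$ and $f(M)=(\detp M+\detp(-M))^{p/m}$, then $\hat f\equiv0$.
\item[ii)] If $p=Q+\frac45$, there is $\kappa=\kappa(n)$ such that $f=\dist(\cdot,\cK_\kappa)^p$ satisfies $\hat f\equiv0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For integers $l\ge2$, let $f_l=f$ in case i), and $f_l=\dist(\cdot,\cK_{l^{-3}})^p$ in case ii). Suppose that no $\hat f_l$ vanishes identically. Let $E_l=\diag(1,1,1/l,\dots,1/l)$, and set
\[
F_l(M)=c_l\,\hat f_l(E_l^{-1}ME_l^{-1}),
\]
with $c_l>0$ chosen so that $\max_{\|M\|=1}F_l=1$. By Lemmas \ref{L:rankone} and \ref{L:envelope}, these functions are even, homogeneous of degree $p$, rank-one convex and locally uniformly Lipschitz. A subsequence converges locally uniformly to a function $F\not\equiv0$ with the same properties.

If $M$ is indefinite, then $F_l(M)=0$ for large $l$. In case ii) this is because $E_l^{-1}ME_l^{-1}$ has norm at most $l^2\|M\|$, while its extreme eigenvalues are at least as far from zero as those of $M$. By continuity, $F$ vanishes at every matrix which is not definite. Being even, it is positive at some positive definite matrix.

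To check \eqref{block}, write $z=(z',z'')\in\R^2\times\R^{m-2}$. Let $\psi=\vf(z',y)\chi(z'')$, where $\vf\in C_0^\infty(\Ho)$ and $\chi\in C_0^\infty(\R^{m-2})$; the factor $\chi$ is omitted when $n=1$. Since $\hat f_l$ is $X$-quasiconvex,
\[
\int_{\Hn}\big[F_l(M+E_l(\hess\psi)E_l)-F_l(M)\big]dg\ge0.
\]
As $l\to\infty$, the matrices $E_l(\hess\psi)E_l$ converge uniformly to $\chi\,(\hess\vf\oplus0)$. We pass to the limit, and then let $\chi$ increase to the indicator function of an open cube. This gives \eqref{block}.

In case ii) we have contradicted Proposition \ref{P:exponent}. In case i), let $\tilde V=V\oplus I$ with $\det V=1$. The map $(z,y)\mapsto(\tilde Vz,y)$ is an automorphism of $\Hn$. Hence $M\mapsto\hat f(\tilde V^{\mathsf T}M\tilde V)$ is $X$-quasiconvex, and it does not exceed $f$. By Lemma \ref{L:envelope} it does not exceed $\hat f$. Applying this to $V^{-1}$ as well, we see that $\hat f$ is $SL_2$-invariant. Since $\tilde V$ commutes with $E_l$, the same is true of $F$. This again contradicts Proposition \ref{P:exponent}.
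\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
Let $f$ be as in Proposition \ref{P:vanish} i), and take $u_0\in C_0^\infty(\Om)$ with $u_0(g_0)=1$. Given $\delta>0$, we apply \eqref{relax} with $U=\Om\setminus\{g_0\}$ and $H=\hess u_0$. We obtain $u=u_0+\psi\in C_0^\infty(\Om)$ with
\[
u(g_0)=1,\qquad\int_\Om f(\hess u)\,dg<\delta^p.
\]
For every $M\in\Sym_m$,
\[
\inf_{A>0}\frac{|\tr(AM)|}{(\det A)^{1/m}}\le m\,f(M)^{1/p}.
\]
Indeed, if $M$ is indefinite we can make the numerator vanish. If $\pm M\ge0$, we take $A=(sI\pm M)^{-1}$ and let $s\to0^+$. Thus at each $g\in\overline\Om$ there is $A>0$ with
\[
|\tr(A\,\hess u(g))|<\big(m\,f(\hess u(g))^{1/p}+\delta\big)(\det A)^{1/m}.
\]
This condition is open in $g$, and convex and homogeneous in $A$. By a partition of unity it is satisfied by a smooth $A$ on $\overline\Om$, which we normalize so that $\det A\equiv1$. Then $\|Lu\|_{L^p(\Om)}\le(m+|\Om|^{1/p})\delta$, and we take $\delta$ small.
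\end{proof}

\begin{proof}[Proof of Theorem \ref{T:nonunique}]
Let $\kappa$ and $f$ be as in Proposition \ref{P:vanish} ii), and let $\cK=\cK_{\kappa/2}$. Eigenvalues are $1$-Lipschitz functions of the matrix. Hence
\begin{equation}\label{cones}
f(M)\le\|M\|^p\ \text{ for all }M,\qquad\|M\|^p\le(4/\kappa)^pf(M)\ \text{ for }M\notin\cK.
\end{equation}
For $v\in C_0^\infty(\Om)$ we set
\[
U(v)=\{g\in\Om:\hess v(g)\notin\cK\},\qquad e(v)=\int_{U(v)}\|\hess v\|^pdg.
\]
The set $U(v)$ is open. It is contained in the support of $v$, because $0\in\cK$.

We claim that there is a constant $C=C(n)$ such that, for every such $v$ and every $\delta>0$, some $\psi\in C_0^\infty(U(v))$ satisfies
\begin{equation}\label{step}
e(v+\psi)\le\tfrac12e(v),\qquad\int_\Om|X_jX_k\psi|^pdg\le Ce(v),\qquad|\psi|+|X_j\psi|\le\delta
\end{equation}
for all $j,k\le m$. Let $\theta=\frac14(\kappa/4)^p$. Since $\hat f\equiv0$ and the unit sphere of $\Sym_m$ is compact, there is a finite family $\mathcal F\subset C_0^\infty(B)$ with the following property: if $\|M\|=1$, then $\int_Bf(M+\hess\vf)<\theta|B|$ for some $\vf\in\mathcal F$.

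Given $g\in U(v)$, let $M=\hess v(g)\ne0$, and choose $\vf\in\mathcal F$ for the matrix $M/\|M\|$. For all small $r$, the function $\psi_{g,r}=\|M\|\vf_{g,r}$ satisfies the last inequality in \eqref{step}, and
\begin{gather*}
\int_{B_d(g,r)}f(\hess v+\hess\psi_{g,r})\le\theta\int_{B_d(g,r)}\|\hess v\|^p,\\
\int_{B_d(g,r)}|X_jX_k\psi_{g,r}|^p\le C\int_{B_d(g,r)}\|\hess v\|^p.
\end{gather*}
By Vitali's theorem we can select finitely many disjoint balls of this kind in $U(v)$, so that the integral of $\|\hess v\|^p$ over the rest of $U(v)$ is at most $\theta e(v)$. Let $\psi$ be the sum of the corresponding functions. Then $\int_{U(v)}f(\hess(v+\psi))\le2\theta e(v)$. Since $U(v+\psi)\subset U(v)$, the first inequality in \eqref{step} follows from \eqref{cones}. The other two are clear, and the claim is proved.

Starting from $u_0$, we define $u_{l+1}=u_l+\psi_l$ by applying the claim to $u_l$ with $\delta=2^{-l-1}\eta$. Then $e(u_l)\le2^{-l}e(u_0)$. By \eqref{step}, the sequence converges uniformly and in $S^{2,p}(\Om)$ to a function $u$. This function is supported in the support of $u_0$, and $|u-u_0|\le\eta$. Since
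\[
\int_\Om\dist(\hess u_l,\cK)^pdg\le e(u_l)\to0,
\]
we have $\hess u\in\cK$ almost everywhere.

It remains to choose the coefficients. Where $M=\hess u(g)$ belongs to $\cK\setminus\{0\}$, let $M^\pm\ge0$ be the positive and negative parts of $M$, let $\Pi$ be the orthogonal projection onto the range of $M^+$, and set
\[
A(g)=\frac{(\tr M^-)\,\Pi+(\tr M^+)(I-\Pi)}{\|M\|}.
\]
Elsewhere we set $A(g)=I$. This matrix is measurable, its eigenvalues lie in $[\kappa/2,m]$, and $\tr(A\,\hess u)=0$ a.e. So \eqref{ell} holds with $\lambda=\min\{\kappa/2,1/m\}$, and $Lu=0$ a.e.

For the last assertion, take $\max u_0=1$ and $\eta=\frac12$. Then $u_l\in C_0^\infty(\Om)$, $\max u_l\ge\frac12$ and $\|Lu_l\|_{L^p(\Om)}\to0$. For each $l$ we can mollify $A$, preserving \eqref{ell}, so that $Lu_l$ changes by less than $1/(l+1)$ in $L^p(\Om)$. Since $\Om$ is bounded, \eqref{abp} fails for the exponent $p$ and for every smaller one.
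\end{proof}

\end{document}
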